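\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{Assumption}{Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\pp}{\mathfrak p}
\newcommand{\hT}{\widehat\Theta}
\newcommand{\hW}{\widehat W}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sign}}

\begin{document}
\title[Sharp-interface limit with unscaled white noise]{Sharp-interface limit of the planar stochastic Cahn-Hilliard equation with unscaled space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

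\begin{abstract}
We determine the sharp-interface limit of the two-dimensional Cahn-Hilliard equation driven by space-time white noise which is neither mollified nor multiplied by a power of the interfacial width $\eps$. Until the interface degenerates, the solution stays uniformly close to the transition profile around a random curve, and this curve converges in law to a stochastic Hele-Shaw/Mullins-Sekerka flow driven by space-time white noise. We show that the limit problem has a solution which is unique in law. Its interfaces have H\"older exponent $3/2$, and the Gibbs-Thomson law holds in the Stratonovich sense without renormalization. For mass preserving noise this law contains an additional explicit bounded term.
\end{abstract}
\maketitle

\section{Introduction}
Let $\D=(0,1)^2$ and $f(u)=u^3-u$. This paper concerns the limit $\eps\to0$ in
\begin{equation}\label{model}
\begin{aligned}
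&du=\Delta w\,dt+\eps^\gamma dW,\qquad w=-\eps\Delta u+\eps^{-1}f(u)&&\text{in }(0,T)\times\D,\\
&\partial_nu=\partial_nw=0&&\text{on }(0,T)\times\partial\D,\\
&u(0)=u_0^\eps&&\text{in }\D,
\end{aligned}
\end{equation}
for the exponent $\gamma=0$. The noise is $W=W^\circ-\varkappa(W^\circ,1)$, where $W^\circ$ is a cylindrical Wiener process on $L^2(\D)$ and $\varkappa\in\{0,1\}$. Thus $\varkappa=0$ gives the standard space-time white noise, and $\varkappa=1$ gives the mass preserving one of \cite{BM24,BM}.

Without noise, the limit is the Hele-Shaw/Mullins-Sekerka problem \cite{Pego,ABC}. The same deterministic limit was obtained for large $\gamma$ in \cite{ABK} for trace class noise and in \cite{BYZ,BM24} for white noise. Uniform convergence of time-discrete approximations, again for large $\gamma$, is shown in \cite{ABNP} and, for discretized white noise, by Ba\v nas and Mukam \cite{BM}. These proofs linearize around a deterministic solution and need noise that moves the interface by much less than $\eps$.

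The noise is expected to survive in the limit when $\gamma=0$. The simulations in \cite{ABNP} (see also \cite{CSSX}) point to a stochastic Mullins-Sekerka problem. Yang and Zhu \cite{YZ} conjecture such a limit and note that no existence result is available for it. For noise that is regular in space and mollified in time they obtain the limiting mass balance, and they treat the interface condition in the radially symmetric case. For the Allen-Cahn equation, random interface motions have been derived from white noise in one dimension \cite{F95} and from regularized noise in higher dimensions \cite{F99,Weber,XZ}.

We show that for $\gamma=0$ the interfaces of \eqref{model} converge in law to the solution of
\begin{equation}\label{MS}
d\chi=\Delta v\,dt+dW\quad\text{in }\D,\qquad 2v=-\sigma\dv n+\tfrac\varkappa2\,\pp\quad\text{on }\G_t,\qquad \sigma=\tfrac{2\sqrt2}3 .
\end{equation}
Here $\chi=1$ outside and $\chi=-1$ inside the curve $\G_t$, $n$ is its outer normal, and $\pp$ is the bounded function \eqref{defp}. The curvature is only a distribution and $v$ is white in time, so the second equation is understood in a weak Stratonovich sense (Definition \ref{defsol}). The main result is Theorem \ref{main}, which includes existence and uniqueness in law for \eqref{MS}. It holds for well-prepared data, until a H\"older norm of the interface reaches an arbitrarily large level or the interface approaches $\partial\D$. We do not treat dimension three. We know of no earlier derivation of a nonlinear stochastic motion of curves from a phase-field equation with unmollified space-time white noise.

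The proof has four parts.
\begin{itemize}
\item We linearize only locally, around the tangent of the actual interface. This gives a uniform bound of order almost $\eps^{1/2}$ for the distance of $u$ from the transition profile (Lemma \ref{Rbound}).
\item The quadratic terms in the Gibbs-Thomson law are of order one on each dyadic time scale between $\eps^3$ and $1$, so their absolute values cannot be summed. On each scale we approximate them by functionals of Gaussian variables. The means cancel by a point reflection and by reversibility of the bulk fluctuations, apart from the term $\pp$ (Lemmas \ref{base} and \ref{step}).
\item The scales are summed in the spirit of the stochastic sewing lemma \cite{Le}. We work with the time integral of $w$, as in Duvaut's treatment of the Stefan problem \cite{Duvaut}, and with the weak Gibbs-Thomson law of \cite{LS}.
\item For the limit problem we obtain an almost Lipschitz stability estimate. A generalized coupling, an idea taken from Kulik and Scheutzow \cite{KS}, turns it into uniqueness in law (Theorem \ref{unique}).
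\end{itemize}

Section \ref{prelim} fixes the notation and defines the limit problem. Section \ref{apriori} contains the estimates on the scale $\eps$, and Section \ref{GT} those on all larger scales. Uniqueness is proved in Section \ref{uniq}, and the limit is taken in Section \ref{limit}.

\section{Notation and preliminaries}\label{prelim}
\subsection{Notation}
From now on $\gamma=0$. Functions on $\D$ are extended to $\mathbb R^2$ by even reflection. We write $\|\cdot\|_p$ for the $L^p$ norm and $(\cdot,\cdot)$ for the duality pairing. For $I=[s,t]$ we put $F_I=F_t-F_s$. For dyadic $\tau=2^{-j}$, $\mathcal P_\tau$ is the set of intervals $[k\tau,(k+1)\tau]$, $k\ge0$. A term is $O(a^\infty)$ if it is $O(a^k)$ for every $k$.

We fix smooth probability densities $\rho$ on $\mathbb R^2$ and $\omega$ on $\mathbb R$, radial and supported in the unit ball. Their dilates of mass one are $\rho_r,\omega_r$. The radial solution $G_r$ of $-\Delta G_r=\delta_0-\rho_r$ that vanishes for $|z|\ge r$ satisfies $|\nabla G_r|\le C/|z|$. The transition profile is $\theta(y)=\tanh(y/\sqrt2)$, and $\int\theta'^2=\sigma$. We set
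\[
\alpha=\tfrac12-\eta,\qquad\beta=\tfrac{1+\alpha}3,\qquad\delta=\eps^\alpha .
\]
The constants $c_0,c_1,c_2,c_*$ below, and constants $C$ in exponents, are absolute in Sections \ref{apriori} and \ref{GT}. The small number $\eta>0$ is chosen after them. Multiplicative constants may depend on all fixed parameters, but not on $\eps$ or on the scale under consideration.

\subsection{Curves}
For a simple closed $C^1$ curve $\G\subset\D$, let $d$ be the signed distance, positive outside. Let $\chi=\sgn d$ and $[n]_a=\sup_{z\ne z'\in\G}|n(z)-n(z')|/|z-z'|^a$. For a family of curves put
\[
\|\G\|_{t,\eps}=\sup_{r,s\le t}\max\Big\{[n_s]_\alpha,\ \frac{\|d_s-d_r\|_\infty}{(|s-r|+\eps^3)^\beta},\ \frac1{\operatorname{dist}(\G_s,\partial\D)}\Big\},\qquad\|\G\|_t=\|\G\|_{t,0},
\]
with $0/0=0$. If this is at most $K$, each curve is a single graph in discs of radius $r_0(K)$ centred on it, and has bounded length.

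Let $\Delta_\G$ be the Laplacian on $\D\setminus\G$ with Dirichlet conditions on $\G$ and Neumann conditions on $\partial\D$. Put $G_\G=(-\Delta_\G)^{-1}$ and $p(t)=e^{t\Delta_\G}1$. For $z\in\G$, let $j_+(t,z)$ and $j_-(t,z)$ be the outer and inner boundary values of $|\nabla p(t)|$.

\begin{lemma}\label{pot}
Let $[n]_\alpha\le K$ and $\operatorname{dist}(\G,\partial\D)\ge1/K$.
\begin{itemize}
\item[(i)] $0\le G_\G(z,z')\le C\log(1+|d(z)|/|z-z'|)$, and $G_\G$ is bounded from $L^\infty$ to $C^{1,\alpha}$ on either side of $\G$.
\item[(ii)] $\|\nabla p(t)\|_\infty\le Ct^{-1/2}e^{-ct}$.
\item[(iii)] Let $\Psi$ be a diffeomorphism, equal to the identity near $\partial\D$, with $a=\|\Psi-\mathrm{id}\|_{C^{1,1/4}}$ small. Then $\int_0^\infty|j_\pm^{\Psi(\G)}(t,\Psi(z))-j^\G_\pm(t,z)|dt\le Ca$.
\end{itemize}
\end{lemma}
\begin{proof}
Parts (i) and (ii) are classical consequences of the maximum principle and the rescaled boundary Schauder estimates \cite[Section 8.11]{GT}, \cite{Lieb}. So is the bound $t^{1/2}\|\nabla e^{t\Delta_\G}\|_{L^1\to L^1}+t\|\partial_te^{t\Delta_\G}\|_{L^\infty\to L^\infty}\le Ce^{-ct}$.

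For (iii), $q=p^{\Psi(\G)}\circ\Psi$ solves $J\partial_tq=\dv(A\nabla q)$ with $J-1$ and $A-I$ of size $Ca$ in $C^{1/4}$. So $q-p$ solves the heat equation with zero data and source $\dv((A-I)\nabla q)-\partial_t((J-1)q)$. In Duhamel's formula, integrate the last term by parts on $(0,t/2)$. This gives $\|q-p\|_\infty\le Cae^{-ct}$, and the Schauder estimate gives $\|\nabla(q-p)\|_\infty\le Cat^{-1/2}e^{-ct}$.
\end{proof}

By (ii), the following function on $\G$ is bounded:
\begin{equation}\label{defp}
\pp(z)=\int_0^\infty\!\!\int_0^\infty\sgn(t-s)\,j_+(s,z)\,j_-(t,z)\,ds\,dt .
\end{equation}
We denote by $\pp^\tau$ the same integral with the additional weight $(1-\eps|t-s|/(2\tau))_+$.

\subsection{The limit problem}
In the next definition $\Theta_t$ stands for $\int_0^tv\,ds$.
\begin{definition}\label{defsol}
A solution of \eqref{MS} consists of a filtered probability space with a cylindrical Wiener process $W^\circ$, a stopping time $T_*\le T$, and adapted continuous processes $\G_t$ and $\Theta_t\in C(\overline\D)$, $t\le T_*$, with $\Theta_0=0$, such that almost surely the following hold.
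\begin{itemize}
\item[(S1)] The curves stay in $\D$. For all $a<1/2$, $\sup_t[n_t]_a<\infty$ and $d\in C^a([0,T_*];L^\infty)$.
\item[(S2)] $\chi_t-\chi_0=\Delta\Theta_t+W_t$ weakly, with Neumann boundary conditions.
\item[(S3)] There are a constant $c\in(0,1]$ and a random $N<\infty$ such that, for all dyadic $\tau$, all $t\in\tau\mathbb N$ with $t\le T_*$, and all vector fields $X\in C^2(\overline\D)$,
\[
\Big|\sum_{\substack{I=[s,s+\tau]\in\mathcal P_\tau\\ I\subset[0,t]}}\Big(\int_{\G_s}+\int_{\G_{s+\tau}}\Big)\Theta_I\,X\cdot n+\int_0^t\!\!\int_{\G_r}\Big(\sigma\dv_\G X-\frac\varkappa2\pp\,X\cdot n\Big)dr\Big|\le N\tau^c\|X\|_{C^2}.
\]
\end{itemize}
It is a $K$-solution if $T_*$ equals $S_K:=T\wedge\inf\{t:\|\G\|_t\ge K\}$.
\end{definition}
The sums in (S3) are trapezoidal sums for the Stratonovich integral $2\int_0^t\int_{\G_s}X\cdot n\circ d\Theta_s$. For smooth $\G$ and $\Theta$, (S3) is the second equation of \eqref{MS}.

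\subsection{The stopping time}
\begin{Assumption}\label{ass}
$\G_{00}\subset\D$ is a smooth simple closed curve, and $K>\|\G_{00}\|_0$. The data $u_0^\eps$ are smooth and deterministic, with $\partial_nu_0^\eps=0$ and
\[
\|u_0^\eps-\theta(d_{00}/\eps)\|_\infty\le C\eps,\qquad\|-\eps\Delta u_0^\eps+\eps^{-1}f(u_0^\eps)\|_\infty\le C .
\]
\end{Assumption}
The usual truncation of $\theta(d_{00}/\eps)$ is an example. Equation \eqref{model} has a unique continuous solution \cite{DD,CW}. We define
\[
\G_t^\eps=\{\rho_\eps*u_t=0\},\qquad\Theta_t^\eps=\int_0^tw_s\,ds,
\]
\[
T_\eps=T\wedge\inf\big\{t:\ \|\G^\eps\|_{t,\eps}\ge K\ \text{ or }\ \|u_t-\theta(d^\eps_t/\eps)\|_\infty\ge\delta\big\}.
\]
Until the end of Section \ref{GT} we drop the superscript $\eps$, and \emph{all times are at most $T_\eps$}.

The \emph{frame} at $(s_0,z_0)$, $z_0\in\G_{s_0}$, is the Cartesian system $z=(x,y)$ with origin $z_0$ and $e_y=n_{s_0}(z_0)$. In it,
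\begin{equation}\label{flat}
|d_t(z)-y|\le C(|z|+|t-s_0|^{1/3}+\eps)^{1+\alpha}.
\end{equation}
Hence $u_{s_0}=\theta(y/\eps)+O(\delta)$ for $|z|\le3\eps$. By the implicit function theorem, $\G_t$ remains a smooth curve that depends continuously on $t$, and the $k$-th derivative of its curvature is $O(\delta\eps^{-1-k})$. Also, $\G_0$ has bounded curvature and is $O(\eps^2)$-close to $\G_{00}$, so $T_\eps>0$.

Let $U_t$ be $\theta(d_t/\eps)$, smoothly truncated to $\pm1$ for $|d_t|\ge\eps^{3/4}$. The truncation causes errors $O(\eps^\infty)$, which we omit. Put $R=u-U$, so that $\|R\|_\infty\le\delta$.

For $t<0$ we set $u_t=u_0$ and $W_t=w_t=\Theta_t=0$. The relation between $w$ and $u$ then holds for $t<0$ up to a bounded function. This error is smaller than the quadratic terms $O(\delta^2/\eps)$ and is absorbed in them below.

We will use a localization formula. Let $r\le b$, and let $\mathbf F$ be supported in $\{|d_{s_0}|\le b\}$. For $|z-z_0|\le Cb$, the coordinate $x$ of $z$ in the frame at $z_0$ equals an arclength difference up to $O(b^{1+\alpha})$. Therefore, if $b^{1+\alpha}\le r$,
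\begin{equation}\label{loc}
(\mathbf F,X)=\int_{\G_{s_0}}X(z_0)\cdot\Big(\int_{|y|\le2b}\omega_r(x)\mathbf F\,dz\Big)ds(z_0)+O\big(b^{1+\alpha}r^{-1}\|\mathbf F\|_1\|X\|_{C^1}\big).
\end{equation}

\subsection{A subset of high probability}
We use two standard estimates. First, let $a\le1/2$ and $S\ge a^C$. Let $k_p$ be predictable kernels, indexed by a set of diameter at most $a^{-C}$ in some $\mathbb R^n$, with $\|k_p\|\le S$ and $\|k_p-k_{p'}\|\le a^{-C}|p-p'|^c$ in $L^2(dt\,dz)$. The exponential martingale inequality and chaining give, for large $N$,
\begin{equation}\label{gauss}
\sup_p\Big|\int(k_p,dW)\Big|\le NS|\log a|\quad\text{outside an event of probability }a^{cN^2}.
\end{equation}
Our parameters $p$ are times, points and directions. The continuity condition follows from the regularity of the kernels, so we only record the standard deviation $S$.

Second, let $Y_I$, $I=[s,t]\in\mathcal P_\tau$, be $\F_t$-measurable with values in $H^{-2}$. Suppose that $\E[Y_I|\F_{s-k\tau}]=0$, $\E\|Y_I\|^2\le S^2\tau^2$ and $(k+1)S^2\le\tau^{-1/4}$. Splitting the sum into $k+1$ martingales and using Doob's inequality gives
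\begin{equation}\label{mart}
\max_{t\le T}\Big\|\sum_{I\subset[0,t]}Y_I\Big\|_{H^{-2}}\le N\tau^{1/4}\quad\text{outside an event of probability }CN^{-2}\tau^{1/4}.
\end{equation}
On each dyadic scale we apply \eqref{gauss} polynomially many times and \eqref{mart} at most twice. Let $\Omega_N$ be the event on which all these bounds hold. Then $\mathbb P[\Omega_N]\to1$ as $N\to\infty$, uniformly in $\eps$. \emph{In Sections \ref{apriori} and \ref{GT}, pathwise statements hold on $\Omega_N$ for $\eps\le\eps_0(K,N)$.} Statements about laws and expectations refer to the whole probability space.

\section{A priori estimates}\label{apriori}
We begin with the spatial regularity of the integrated chemical potential.
\begin{lemma}\label{lip}
Let $\eps^3\le\tau\le1/2$ and $L_\tau=\tau^{1/2}(\tau+\eps)^{-\eta}|\log\tau|^2$. If $|I|\le\tau$, then
\[
|\Theta_I(z)-\Theta_I(z')|\le CL_\tau(|z-z'|+\tau^2).
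\]
\end{lemma}
\begin{proof}
We may take $\tau$ dyadic. We have $-\Delta\Theta_I=W_I-U_I-R_I$. For $\tau\le\eps$ put $r=(\tau/\eps)^{1/2}\in[\eps,1]$ and write
\[
\Theta_I=\rho_r*\Theta_I+G_r*(W_I-U_I-R_I).
\]
Since $w=-\eps\Delta R+O(\delta/\eps)$, the first term has gradient at most $C\tau\delta/(\eps r)=C\delta r\le CL_\tau$. The same bound holds for $G_r*R_I$. With $b=C(\eps+\tau^\beta)$ and $s\in I$ we have $|U_I|\le C\tau^\beta b^{-1}e^{-|d_s|/b}$. Hence $|\nabla G_r*U_I|\le C\tau^\beta|\log\tau|\le CL_\tau$. The difference of $G_r*W_I$ at $z$ and $z'$ has standard deviation at most $C\tau^{1/2}|\log\tau|^{1/2}(|z-z'|+\tau^2)$, so \eqref{gauss} applies.

For $\tau>\eps$ use the Neumann Green function in place of $G_r$. The first term is then constant, and $R_I$ contributes $C\delta\le CL_\tau$.
\end{proof}

\subsection{The transition layer}
Let $\mathcal L=-\Delta+f'(\theta(y))$ on $\mathbb R^2$. The operator $-\partial_y^2+f'(\theta)$ is nonnegative, has kernel $\mathbb R\theta'$, and has a spectral gap.

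\begin{lemma}\label{semi}
Let $k_t(z,z')$ be the kernel of $e^{t\Delta\mathcal L}$ and $E(z')=e^{|z-z'|/M^3}$. For large $M$ and $0<t\le2M$,
\[
t^{1/4}\|Ek_t(z,\cdot)\|_2+t^{1/2}\|E\Delta_{z'}k_t(z,\cdot)\|_1+t^n\|E\partial_t^nk_t(z,\cdot)\|_1\le C_nM^C,
\]
where the exponent does not depend on $n$.
\end{lemma}
\begin{proof}
For bounded $t$ these are the usual fourth order parabolic kernel bounds. Let $|\arg\zeta|\le3\pi/4$, $|\zeta|\ge1/(2M)$ and $(\zeta-\Delta\mathcal L)v=F$. Put $v_0=(\zeta+\Delta^2)^{-1}F$. Then $v_1=v-v_0=\Delta q$, where $\zeta q=\mathcal Lv_1+f'(\theta)v_0$. Testing with $v_1$ and using $\mathcal L\ge0$ gives
\[
|\zeta|\|\nabla q\|_2^2+(\mathcal Lv_1,\overline{v_1})\le C\|v_0\|_2\|v_1\|_2 .
\]
From $\|v_1\|_2^2\le\|\nabla q\|_2\|\nabla v_1\|_2$ and $f'\ge-1$ we get $\|v_1\|_2^2\le\|\nabla q\|_2^2+(\mathcal Lv_1,\overline{v_1})$. Hence $\|v\|_2\le CM^2\|F\|_2$, and by elliptic regularity $\|v\|_{H^4}\le CM^2\|F\|_2$.

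Conjugation by a smooth exponential weight of rate $2M^{-3}$ changes $\Delta\mathcal L:H^4\to L^2$ by $O(M^{-3})$, so the bound persists in the weighted space. The Dunford integral gives $\|\partial_t^ne^{t\Delta\mathcal L}\|\le C_nM^2t^{-n-1}$ there, for $1\le t\le2M$. Composing with the short time bounds finishes the proof.
\end{proof}

\begin{lemma}\label{layer}
There is $c_0>0$ with the following property. Fix $a\in(0,c_0]$ and let $M=\eps^{-a}$. In the frame at $(s_0,z_0)$ put $v(t,z)=u(s_0+\eps^3t,\eps z)-\theta(y)$. There are numbers $a_0,a_1=O(\delta M^{1/2})$ such that
\[
v=(a_0+a_1x)\theta'(y)+g+O(\delta M^{-1/20})\qquad\text{for }|z|\le M^{1/40},\quad0\le t-M\le M^{1/40}.
\]
Here $g$ is adapted and $|g|\le M^C\eps^{1/2}$. Given $\F_{s_0}$, it is a centred Gaussian field with standard deviation at most $M^C\eps^{1/2}$, whose law is invariant under $g\mapsto-g(t,-z)$.
\end{lemma}
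\begin{proof}
With $\xi$ the rescaled noise, $\partial_tv=\Delta(\mathcal Lv+3\theta v^2+v^3)+\eps^{1/2}\xi$. By \eqref{flat}, $|v|\le C\delta(M^{1/3}+|z|)^{3/2}$ for $0\le t\le2M$. Let $m=M^{9/10}$. Choose $\varphi\in C_c^\infty(0,1)$ with integral one and vanishing moments of orders $1,\dots,n$, and put $\bar v(t)=\int\varphi(r)v(t-mr)dr$.

\textbf{1.} By Duhamel's formula and Lemma \ref{semi}, for $|z|\le M$,
\[
v(t)=e^{t\Delta\mathcal L}v(0)+g_0(t)+O(M^C\delta^2),\qquad g_0(t)=\eps^{1/2}\int_0^te^{(t-s)\Delta\mathcal L}1_{\{|z|\le M^4\}}\xi\,ds .
\]
The noise outside the disc contributes $O(\eps^\infty)$. By Taylor's formula, for $t\ge M$ the first term differs from its time average by at most $C_n\delta M^C(m/M)^n$. This is $O(\delta/M)$ for large $n$. So $v-\bar v=g+O(\delta/M)$ with $g=g_0-\bar g_0$, if $c_0$ is small. The operator $\mathcal L$ commutes with $z\mapsto-z$, so $g$ has the stated properties.

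\textbf{2.} Consider time $M$ and $|z|\le M^{1/3}$. There $\mathcal L\bar v=\eps\bar w+O(\delta^2M)$. We express $\bar w$ through increments of $\Theta$ and apply Lemma \ref{lip} with $\tau=m\eps^3$. This gives
\[
\eps|\bar w(z)-\bar w(0)|\le C\delta m^{-1/2}M^{1/3}|\log\eps|^2\le\delta M^{-1/10}.
\]
Let $b(x)=\sigma^{-1}\int\bar v\theta'dy$, with a smooth cutoff at $|y|\sim M^{1/3}$. Then $-\sigma b''=2\eps\bar w(0)+O(\delta M^{-1/10})$ and $|b|\le C\delta M^{1/2}$ on an interval of length $M^{1/3}$. It follows that $\eps\bar w(0)$, $b''$ and $\mathcal L(\bar v-b\theta')$ are $O(\delta M^{-1/10})$.

For each $x$, the function $\bar v-b\theta'$ is orthogonal to $\theta'$ up to $O(\eps^\infty)$. The spectral gap, an energy estimate with weight $e^{-c|z-z'|}$, and elliptic regularity give $\bar v-b\theta'=O(\delta M^{-1/10})$ for $|z|\le M^{1/4}$. On $|x|\le M^{1/40}$, the function $b$ is affine up to $O(\delta M^{-1/20})$. Finally $|\partial_t\bar v|\le C\delta M^{1/2}/m$, which extends the conclusion to the stated times.
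\end{proof}

\subsection{$L^\infty$-estimate}
Fix $\eta_1>0$ so small that $|g|\le\delta M^{-1/20}$ in Lemma \ref{layer} when $M=\eps^{-\eta_1}$.

\begin{lemma}\label{Rbound}
Let $M=\eps^{-\eta_1}$, $D=M^{1/40}/4$ and $\delta_1=\delta M^{-1/20}$. Then $\|R_t\|_\infty\le C\delta_1$. The curvature of $\G_t$ is at most $C\delta_1/\eps$, and in discs of radius $D\eps$ the curve lies within $C\eps\delta_1$ of a line. Moreover $\|d_I\|_\infty\le C\eps\delta_1$ for $|I|\le D\eps^3$.
\end{lemma}
\begin{proof}
In the region of Lemma \ref{layer}, $u$ is within $C\delta_1$ of a planar profile that does not depend on time. This proves the statements about $\G$, and the bound for $R$ where $|d_t|\le D\eps$.

For the bulk, let $\mathsf K_t$ be the kernel of $e^{t\mathcal A}$, where $\mathcal A=2\eps^{-1}\Delta-\eps\Delta^2$. Let $\nu_t$ be normalized arclength on $\G_t$. With zero initial data, solve
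\[
d\zeta=-\eps^{-1}\zeta\,dt+d(W,1),\qquad dZ=\big(\mathcal AZ+\eps^{-1}\Delta(3\chi R^2+R^3)-\eps^{-1}\zeta\nu_t\big)dt+dW .
\]
The mean of $Z$ is $\zeta$. Both $\zeta$ and the mean-free part of the stochastic convolution have variance $O(\eps|\log\eps|)$. Also
\[
\int_0^T\eps^{-1}\|\Delta\mathsf K_t\|_1dt\le C|\log\eps|,\qquad\|\mathsf K_t*(\nu_s-1)\|_\infty\le C(\eps/t)^{1/2}e^{-ct/\eps}.
\]
Hence $\|Z\|_\infty\le C\eps^{1/2}|\log\eps|^2\le\delta_1$.

Let $\tau=D\eps^3$ and $|d_t(z)|\ge D\eps$. On $[t-\tau,t]\times B(z,D\eps/2)$ the function $u-\chi_t(z)-Z$ solves $\partial_tF=\mathcal AF$ and equals $R-Z$, up to $O(\eps^\infty)$. For $s\le\tau$, the kernel $\mathsf K_s$ and its derivatives have mass $O(\eps^\infty)$ outside this disc. Therefore
\begin{equation}\label{maxp}
\|(R-Z)_t\|_\infty\le\max\big\{C\delta_1,\ \|\mathsf K_\tau\|_1\|(R-Z)_{t-\tau}\|_\infty+O(\eps^\infty)\big\}.
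\end{equation}
For $t\le\tau$ the same argument, started at time $0$, gives $\|(R-Z)_t\|_\infty\le C\delta_1$.

After dilation, $\mathsf K_\tau$ has Fourier transform $e^{-2|k|^2-|k|^4/D}$. Expanding in $1/D$, it equals a Gaussian times $1+\sum_{1\le j<n}D^{-j}q_j$ up to $O(D^{-n})$ in $L^1$, where $q_j$ is a polynomial of degree $4j$. This factor is positive for $|z|\le D^{1/8}$. Since $\int\mathsf K_\tau=1$, we obtain $\|\mathsf K_\tau\|_1=1+O(\eps^\infty)$. Iterating \eqref{maxp} at most $T\eps^{-3}$ times proves the lemma.
\end{proof}

\section{Error analysis of the Gibbs-Thomson law}\label{GT}
Let $\mathcal V_r[X]=\eps\int(|\nabla U_r|^2\dv X-\nabla U_r\otimes\nabla U_r:\nabla X)$. The diffuse counterpart of a summand in (S3) is, for $I=[s,t]$,
\[
A_I[X]=\tfrac12\big(\Theta_I,X\cdot\nabla(U_s+U_t)\big)+\int_I\Big(\mathcal V_r[X]-\frac\varkappa2\int_{\G_r}\pp^{|I|}X\cdot n\Big)dr .
\]
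We estimate the error
\[
\mathcal E_\tau=\sup_{t\le T_\eps}\ \sup_{\|X\|_{C^2}\le1}\Big|\sum_{I\in\mathcal P_\tau,\ I\subset[0,t]}A_I[X]\Big|
\]
by induction from small to large $\tau$. For consecutive intervals $I',I''$, the quantity $A_{I'\cup I''}-A_{I'}-A_{I''}$ consists of the terms with $\pp$ and of
\begin{equation}\label{defect}
D[X]=\tfrac12(\Theta_{I'},X\cdot\nabla U_{I''})-\tfrac12(\Theta_{I''},X\cdot\nabla U_{I'}).
\end{equation}

\subsection{The smallest time steps}
\begin{lemma}\label{base}
Let $c_0$ be small and $c_1=c_0/100$. Then $\mathcal E_\tau\le C\tau^{c_1}$ for dyadic $\tau\in[\eps^3,\eps^{3-c_1}]$.
\end{lemma}
\begin{proof}
Let $M=\eps^{-c_0}$, $I=[s,t]\in\mathcal P_\tau$ and $r\in I$. In this proof $U$ is $U_s$ or $U_t$, and $R=u_r-U$. Thus $|R|\le C\delta M^{1/200}$. Put $w(U)=-\eps\Delta U+f(U)/\eps=-\theta'(d/\eps)\Delta d$. Expanding $f$ and integrating by parts gives
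\begin{equation}\label{ident}
\begin{aligned}
(w_r,X\cdot\nabla U)+\mathcal V[X]&=(\mathbf q,X)+\eps^{-1}(R^3,X\cdot\nabla U)-\eps(R,2\nabla X:\nabla^2U+\Delta X\cdot\nabla U),\\
\mathbf q&=R\nabla w(U)+3\eps^{-1}UR^2\nabla U .
\end{aligned}
\end{equation}
The last two terms of the first line, the variation of $\mathcal V_r$ over $I$, and $\pp^\tau$ are all $O(\eps^{1/3})$. We localize $(\mathbf q,X)$ by \eqref{loc}, using $\omega_\eps$, the time $s_0=s-M\eps^3$ and $b=\eps M^{1/40}/4$.

We pass to the variables of Lemma \ref{layer}. Let $v_*$ be $v$ at the chosen endpoint of $I$. By the implicit function theorem, the interface at that time is the graph of $\mathsf h=-(\rho*v_*)(\cdot,0)/(\rho*\theta')(0)$, up to $O(M^C\delta^2)$ in $C^4$. With $\mathsf R=v+\mathsf h\theta'$, the inner integral in \eqref{loc} equals $\eps^{-1}Q(v)+O(\eps^{1/3})$, where
\[
Q(v)=\int_{|y|\le M^{1/40}/2}\omega(x)\big[\mathsf R\nabla(\mathsf h''\theta')+3\theta\theta'\mathsf R^2e_y\big]dz .
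\]
Neither $\mathsf R$ nor $\mathsf h''$ changes when $(a_0+a_1x)\theta'$ is added to $v$. Since $\mathsf R,\mathsf h'',\mathsf h'''=O(\delta M^{1/200})$, Lemma \ref{layer} gives $Q(v)=Q(g)+O(\delta^2M^{-1/25})$.

The form $Q$ changes sign under $g\mapsto-g(t,-z)$, so $\E[Q(g)|\F_{s_0}]=0$. Apply \eqref{mart} to the vector measures $Y_I=1_{\{s_0\le T_\eps\}}\eps^{-1}\int_IQ(g)\,dr\,ds(z_0)$ on $\G_{s_0}$, averaged over the two endpoints. We obtain $\mathcal E_\tau\le C(\eps^{-2\eta}M^{-1/25}+\eps^{1/3}+\tau^{1/4})\le C\tau^{c_1}$.
\end{proof}

\subsection{Gaussian approximation}
Let $\tau\in[\eps^{3-\eta_1/50},\tau_0]$ be dyadic, with $\tau_0=\tau_0(K,N)$ small. Put
\[
\la=\tau^{1/3},\qquad\varrho=\la+\eps/\la,\qquad M=\lfloor\varrho^{-c_2}\rfloor,\qquad c_*=c_1c_2/20 .
\]
We call a term \emph{negligible} if it is $O(M^C\varrho^{1/6})$ or $O(M^{-\infty})$. We take $c_2$ so small that all such terms below are $O(M^{-1})$. We write $A\lesssim B$, or $A=\widetilde O(B)$, if $|A|\le C\varrho^{-C\eta}B$. Since $\varrho$ is bounded by a fixed positive power of $\la$, we have $|\log\la|\lesssim1$ and $L_\tau\lesssim\la^{1+\alpha}$. Lemmas \ref{resc}--\ref{step} use the following induction hypothesis.
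\begin{Assumption}\label{ind}
$\mathcal E_{\tau'}\le(\tau')^{c_*}$ for all dyadic $\tau'\in[\eps^3,\tau]$.
\end{Assumption}

Take $s_0\in\tau\mathbb Z$ and a frame at $(s_0,z_0)$. In it, $\G_t$ is locally a graph $y=h_t(x)$. For $0\le t\le2M^6$ and $|z|\le M^2$ set
\[
H_t(x)=\frac{h_{s_0+\tau t}(\la x)}{\la^{1+\alpha}},\qquad\hT_t(z)=\frac{\Theta_{s_0+\tau t}(\la z)}{\la^{2+\alpha}},\qquad\hW_t(z)=\frac{W_{s_0+\tau t}(\la z)}{\la^\alpha}.
\]
Then $[H']_\alpha\le C$, $|H|\le CM^3$ and $|H'|\le CM$, and $|H_I|\le C$ for $|I|\le1$. The spatial covariance of $\hW$ is $\la^{2\eta}(\delta_0-\varkappa\la^2)$.

\begin{lemma}\label{resc}
Let $I\subset[0,2M^6]$. Let $\phi(z)$ and $\psi(x)$ be supported within distance $M^2$ of the origin, with $\|\phi\|_{W^{1,\infty}},\|\psi\|_{C^2}\le1$ and $\Delta\phi$ a finite measure. Then
\begin{equation}\label{lin}
(\hT_I,\Delta\phi)+2\int H_I\,\phi(x,0)\,dx+(\hW_I,\phi)\quad\text{and}\quad\int\Big(2\hT_I(x,0)\psi-\sigma\psi''\int_IH_r\,dr\Big)dx
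\end{equation}
are negligible. Moreover $|\hT_I(z)|\lesssim1+|z|$ if $|I|\le1$.
\end{lemma}
\begin{proof}
\textbf{1.} Put $\mathsf U_t(x,y)=\la^{-\alpha}\theta\big(\la(y-\la^\alpha H_t(x))/\eps\big)$. Since $|d_t-(y-h_t)|\le CM^2\la^{2\alpha}|y-h_t|$, the rescaled function $\la^{-\alpha}U$ differs negligibly from $\mathsf U$ in $L^1(dy)$, for each $x$. The increment $\mathsf U_I$ has a fixed sign in $y$ and integral $-2H_I(x)$. It is supported in $|y|\le\varrho^{1/3}$, up to $O(\eps^\infty)$. Also $\la^{-\alpha}|R|\le\varrho^\alpha$. So $u_I=\Delta\Theta_I+W_I$ gives the first claim.

\textbf{2.} We return to the original variables, where $|I|\le2M^6\tau$. Let $X=\psi_\la(x)e_y$ with $\psi_\la=\la^{-1}\psi(\cdot/\la)$, cut off in $y$ at a fixed distance. Let $\tau_*$ be the smallest dyadic number not less than $\eps^3$. By \eqref{ident},
\begin{equation}\label{crude}
|A_J[X]|\le C|J|\big(\eps^{-2\eta}\|\psi_\la\|_1+\delta\|\psi_\la'\|_1+\eps\delta\|\psi_\la''\|_1\big)\qquad\text{if }|J|\le\tau_* .
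\end{equation}
Apply Lemma \ref{lip} in \eqref{defect} for each fixed $x$. It shows that splitting an interval $J$ with $|J|\ge\tau_*$ in two changes $A_J[X]$ by at most $C|J|^{1-2\eta}\|\psi_\la\|_1$.

The part of $I$ before time $0$ contributes $O(|I|\|\psi_\la\|_1)$, because $\G_0$ has bounded curvature. Split the rest into dyadic intervals of length at least $\tau_*$, at most two of each length, and two end pieces shorter than $\tau_*$. Let $\tau'$ be dyadic and comparable to $\max(\la^{6/c_*},\tau_*)$, and bisect all longer intervals down to length $\tau'$. The total cost is at most $CM^6\tau(\tau')^{-2\eta}\|\psi_\la\|_1$.

If $\tau'=\tau_*$, apply \eqref{crude} to all pieces. Otherwise apply it to the end pieces, and bound the others by $C(\tau')^{c_*}\|X\|_{C^2}\le C\la^3$, using Assumption \ref{ind}. In both cases
\[
\la^{-2-\alpha}|A_I[X]|\le CM^C\big(\la^{1/2-12\eta/c_*}+(\eps/\la)^\alpha\big),
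\]
which is negligible for small $\eta$.

By Lemma \ref{lip}, the first term of $A_I$ is $2\int\psi_\la\Theta_I(x,0)dx+O(M^CL_\tau(\la^{1+\alpha}+\eps))$. Next,
\[
\mathcal V_r[X]=-\eps\int\psi_\la'\,\partial_xU\,\partial_yU=\sigma\int\psi_\la'\big(h_r'+O(M^3\la^{3\alpha}+\delta)\big)dx .
\]
The term with $\pp$ is $O(M^C\tau)$. This proves the second claim. The last claim follows by taking $\psi=\omega$ and using Lemma \ref{lip}.
\end{proof}

We now freeze the curve $\G=\G_{s_0}$ and compare $\Theta$ with
\[
\Theta_t^\G=\int_{s_0}^t\big(1-e^{2(t-r)\Delta_\G/\eps}\big)G_\G\,dW_r .
\]
This process is Gaussian given $\F_{s_0}$, and solves $(\frac\eps2\partial_t-\Delta_\G)\Theta^\G=W_t-W_{s_0}$. Its rescaling is denoted by $\hT^\G$. The spectral theorem gives $\operatorname{Var}(\Theta_I^\G,\phi)\le|I|\|G_\G\phi\|_2^2$ and $\operatorname{Var}(\Theta_I^\G,\phi)\le|I|^2\eps^{-1}(\phi,G_\G\phi)$. By Lemma \ref{pot}(i) and \eqref{gauss}, for $|I|=\tau$ and $d=d_{s_0}$,
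\begin{equation}\label{TG}
|\rho_\la*\Theta^\G_I|\le C\min\big\{(|d|+\la)\tau^{1/2}|\log\la|^2,\ \tau\delta/\eps\big\}.
\end{equation}
In rescaled time put $I'=[M^6,M^6+1]$ and $I''=[M^6+1,M^6+2]$.

\begin{lemma}\label{dir}
For $I\in\{I',I''\}$ and $|z|\le M^2$ we have $|\hT_I-\rho*\hT_I^\G|\lesssim1$.
\end{lemma}
\begin{proof}
By Lemma \ref{lip} it suffices to estimate $\Xi_t=\rho_\la*(\Theta-\Theta^\G)_{[t-\tau,t]}$, for $s_0+\tau\le t\le s_0+2M^6\tau$. Where $|d|>\la$ we have $U=\pm1$ and $\frac\eps2w=R-\frac{\eps^2}2\Delta R+O(\delta^2)$. Hence
\[
\big(\tfrac\eps2\partial_t-\Delta\big)\Xi=-\tfrac{\eps^2}2\Delta\rho_\la*R_{[t-\tau,t]}+O(\delta^2)\qquad\text{in }\{|d|>2\la\}.
\]
The heat potential in $\D$ of the first source term is $O(\eps^2\delta|\log\la|)$, and we subtract it. By Lemma \ref{resc}, used at every $z_0$, and by \eqref{TG}, the lateral boundary values are $\widetilde O(\la^{2+\alpha})$. The initial values are $O(\tau\delta/\eps)$. With $t'=2(t-s_0-\tau)/\eps$, the maximum principle gives
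\[
|\Xi_t|\lesssim\la^{2+\alpha}+\frac{\tau\delta}\eps p(t')+\delta^2\int_0^{t'}p(r)\,dr .
\]
For $t'$ comparable to $M^6\tau/\eps$, Lemma \ref{pot}(ii) bounds the last two terms by $C|d|L_\tau(M^{-3}+M^3\eps^{1/3})$. This is $\widetilde O(\la^{2+\alpha})$ for $|d|\le M^2\la$, because $\eps^{1/2}\le\varrho$. In the strip $|d|\le2\la$ the bound for the boundary values applies.
\end{proof}

Let $\varphi$ be an even Schwartz function with $\widehat\varphi\in C_c^\infty$ and $\widehat\varphi=1$ near $0$. Let $\zeta$ be a radial cutoff, equal to $1$ for $|z|\le M^2/2$ and to $0$ for $|z|\ge M^2$. Define
\begin{align*}
\phi_s^x(x',y)&=\frac{\zeta}{2\pi}\int\big(\widehat\varphi(k/M)-\widehat\varphi(Mk)\big)e^{ik(x'-x)-|k||y|-\sigma|k|^3s/2}dk,\\
\psi^x(x',y)&=\zeta\,\varphi_M(x'-x)e^{-y^2/M^2},\qquad\Phi(x,y)=\omega_{M^{-2}}(x)\,\omega_{M^{-4}}(y),\qquad\Psi=G_M*\nabla\Phi,
\end{align*}
and the conditionally Gaussian variables
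\begin{align*}
\mathfrak H_t(x)&=-\tfrac12\int_0^t(\phi^x_{t-r},d\hW_r),\\
\mathsf H_I(x)&=\mathfrak H_I(x)-\tfrac12(\hW_I,\psi^x)-\tfrac12(\hT_I^\G,\rho*\Delta\psi^x),\\
\mathsf B_I&=-(\hT_I^\G,\rho*\rho_M*\nabla\Phi)-(\hW_I,\Psi)-2\int\mathsf H_I(x)\Psi(x,0)\,dx .
\end{align*}

\begin{lemma}\label{approx}
For $|x|\le3M$, $t\in I'\cup I''$ and $I\in\{I',I''\}$,
\begin{itemize}
\item[(i)] $H_t=\mathfrak H_t+\varphi_M*(\zeta H_t)+O(M^{-1})$,
\item[(ii)] $H_I=\mathsf H_I+\widetilde O(M^{-1})$,
\item[(iii)] $(\nabla\hT_I,\Phi)=\mathsf B_I+\widetilde O(M^{-1})$.
\end{itemize}
\end{lemma}
\begin{proof}
The frequencies of $\phi_s^x$ lie between $c/M$ and $CM$. So the cutoff $\zeta$ changes it by $O(M^{-\infty})$, and $\phi^x_s=O(M^{-\infty})$ for $s\ge M^4$. Up to such errors, $\Delta\phi_s^x$ is the measure $-2|\partial_x|\phi_s^x(\cdot,0)$ on the line $y=0$. Eliminating $\hT$ from the two expressions in \eqref{lin} shows that, for every interval $J$ and $\phi=\phi^x_s$,
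\[
(H_J,\phi(\cdot,0))+\tfrac\sigma2\int_J(H_r,|\partial_x|^3\phi(\cdot,0))\,dr+\tfrac12(\hW_J,\phi)
\]
is negligible. Integration by parts in time allows the test function $\phi^x_{t-r}$, at the cost of a factor $M^C$. This gives $(\varphi_{1/M}-\varphi_M)*(\zeta H_t)=\mathfrak H_t$ up to a negligible term. Since $[H']_\alpha\le C$, (i) follows.

For (ii), test the first expression in \eqref{lin} with $\psi^x$. Then use Lemma \ref{dir} and $\|\Delta\psi^x\|_1\le C/M$. For (iii), write $\nabla\Phi=\rho_M*\nabla\Phi-\Delta\Psi$. The first part has $L^1$ norm $O(1/M)$, and Lemma \ref{dir} applies. For the second part use \eqref{lin}, (ii) and $\int|\Psi(x,0)|dx\le C\log M$.
\end{proof}

\subsection{The induction step}
We abbreviate $\mathsf H'=\mathsf H_{I'}(0)$, $\mathsf B'=\mathsf B_{I'}$, and likewise for $I''$.

\begin{lemma}\label{cov}
If $s_0\ge0$, then $\la^{-2\eta}\,\E[\mathsf B'\mathsf H''-\mathsf B''\mathsf H'|\F_{s_0}]=\varkappa(\pp^{2\tau}-\pp^\tau)(z_0)\,e_y+O(M^{-1})$.
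\end{lemma}
\begin{proof}
We use the rescaled variables. By construction, $\mathsf H_I(0)$ (sign $+$) and $\mathsf B_I$ (sign $-$) have the form
\[
\int\big(k^\pm_{I,r}+F_{I,r}f^\pm,d\hW_r\big),\qquad F_{I,r}=\int_{E_{I,r}}e^{t\Delta_\G}dt,\quad E_{I,r}=\tfrac{2\la}\eps(I-r)\cap[0,\infty).
\]
The functions $k^\pm_{I,r}$ and $f^\pm$ are bounded by $M^C$, are supported in $B=\{|z|\le2M^2\}$, and have parity $\pm$ under $z\mapsto-z$. The $f^\pm$ do not depend on $I$.

\textbf{1.} Consider the part $\delta_0$ of the covariance. The pairing of $k^+$ with $k^-$ vanishes by parity. The term $(f^-,F_{I',r}F_{I'',r}f^+)$ is symmetric in $I',I''$, since these operators are self-adjoint and commute. It therefore cancels.

For the mixed terms let $O=\{|z|<\la^{-1/6},\ |y|>\la^{1/6}\}$. This set is symmetric, and it is disjoint from $\G$ by \eqref{flat}. With the Dirichlet Laplacian $\Delta_O$ in place of $\Delta_\G$, the mixed terms vanish by parity. The kernel of $e^{t\Delta_\G}-e^{t\Delta_O}$ is nonnegative, so the error is at most $M^C\sup(G_\G-G_O)1_B$. By the maximum principle this is at most $M^C\sup_{O^c}G_\G1_B$. Lemma \ref{pot}(i) and the symmetry of $G_\G$ bound it by $CM^C\la^{1/6}$, which is negligible.

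\textbf{2.} Consider the part $-\varkappa\la^2$. The numbers $\la(k^\pm_{I,r},1)$ are negligible. In the original variables, $\la^2F_{I,r}1$ is a time integral of $p$, so its Laplacian is bounded by $1$. Lemma \ref{pot}(i) gives, on $B$ and up to negligible terms,
\[
\la F_{I,r}1=J_+y_++J_-y_-,\qquad J_\pm=\int_{\la^2E_{I,r}}j_\pm(t,z_0)\,dt,\quad y_\pm=\max(\pm y,0).
\]
Integration by parts gives $(f^+,y_\pm)=-\frac12+O(M^{-1})$ and $(f^-,y_\pm)=\pm\frac12e_y+O(M^{-1})$; for the latter we use that $\Psi(\cdot,0)$ is odd. By Young's inequality $\int J_\pm^2dr\le C$. So the quantity in the lemma equals
\[
\frac\varkappa2e_y\int_0^\infty(J'_+J''_--J'_-J''_+)\,dr+O(M^{-1}).
\]
Since $j_\pm(t)\le C/t$, extending the integral to $r<0$ costs $O(M^{-6})$. For $u>0$, the set of $t'\in I'$ with $t'+u\in I''$ has measure $(2-u)_+-2(1-u)_+$. By Fubini's theorem the extended integral is $2(\pp^{2\tau}-\pp^\tau)(z_0)$.
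\end{proof}

\begin{lemma}\label{step}
If $\tau\ge\frac12\eps^{3-c_1}$, then $\mathcal E_{2\tau}\le\mathcal E_\tau+C\tau^{2c_*}$.
\end{lemma}
\begin{proof}
For $I=[s,s+2\tau]\in\mathcal P_{2\tau}$ put $s_0=s-M^6\tau$, so that the two halves of $I$ become $I',I''$. We compute \eqref{defect} for $\|X\|_{C^2}\le1$, up to errors $\widetilde O(\la^{2+2\alpha}M^{-1})$.

\textbf{1.} By Lemma \ref{lip} we may replace $\Theta$ by $\rho_{\tau^2}*\Theta$, whose increments have gradient $\widetilde O(\la^{1+\alpha})$. We keep the notation $\Theta$. Integrate by parts in \eqref{defect}. The term with $\dv X$ is $\widetilde O(\la^{3+2\alpha})$ by Lemma \ref{resc}. Formula \eqref{loc} with $b=\la$ and $r=\la M^{-2}$ leaves
\[
D[X]=-\tfrac12\la^{2+2\alpha}\int_{\G_{s_0}}X\cdot\mathbf D\,ds,\qquad\mathbf D=\int\omega_{M^{-2}}(x)\big(\nabla\hT_{I'}\mathsf U_{I''}-\nabla\hT_{I''}\mathsf U_{I'}\big)dz .
\]
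Since $|H'|\le CM$, on the support of $\omega_{M^{-2}}$ we may replace $\mathsf U_J(x,y)$ by $\mathsf u_J(y)=\mathsf U_J(0,y)$. The error in $L^1(dy)$ is $O(M^{-1})$.

\textbf{2.} For $J\in\{I',I''\}$ let $\mathbf g(y)=\int\omega_{M^{-2}}(x)\nabla\hT_J\,dx$. We claim that, for $|y|\le M^{-4}$,
\begin{equation}\label{kink}
\mathbf g(y)=(\nabla\hT_J,\Phi)+\tfrac12e_y\int\sgn(y-y')\mathsf u_J(y')\,dy'+\widetilde O(M^{-1}).
\end{equation}
Indeed, an $x$-derivative can be moved to $\omega_{M^{-2}}$ at the cost of a factor $M^2$. So the first component of $\mathbf g$ varies by $\widetilde O(M^{-2})$. For the second component, integrate $\partial_y^2\hT_J=\la^{-\alpha}u_J-\hW_J-\partial_x^2\hT_J$ against $\omega_{M^{-2}}(x)$ over a $y$-interval of length at most $2M^{-4}$. The noise contributes $\widetilde O(M^{-1})$ by \eqref{gauss}, the last term contributes $\widetilde O(M^{-2})$, and $\la^{-\alpha}u_J$ may be replaced by $\mathsf u_J$. This gives \eqref{kink} up to a constant vector. Averaging against the even function $\omega_{M^{-4}}$ identifies the constant, since $\mathsf u_J$ is concentrated in $|y|\le\varrho^{1/3}$.

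\textbf{3.} Write $\mathsf u_J$ as an integral of translates of the even function $\theta'$. Then
\[
\iint\sgn(y-y')\mathsf u_{I'}(y')\mathsf u_{I''}(y)\,dy'dy=k(H_{I'}(0),H_{I''}(0)),\qquad k(a,b)=\int_0^a\!\!\int_0^bS(p+q)\,dq\,dp,
\]
with a deterministic odd function $S$, $|S|\le4$. By \eqref{kink} and Lemma \ref{approx},
\[
\mathbf D=\mathsf D+\widetilde O(M^{-1}),\qquad\mathsf D=-2(\mathsf B'\mathsf H''-\mathsf B''\mathsf H')+k(\mathsf H',\mathsf H'')e_y .
\]
The last term has conditional mean zero, because $k(-a,-b)=-k(a,b)$. As $\la^{2+2\alpha+2\eta}=\tau$, Lemma \ref{cov} shows that the conditional mean of $\mathsf D$ contributes
\[
\varkappa\tau\int_{\G_{s_0}}(\pp^{2\tau}-\pp^\tau)X\cdot n
\]
to $D[X]$. This cancels the terms with $\pp$ in $A_I-A_{I'}-A_{I''}$, up to $\tau$ times a negligible term. Indeed, by interpolation $\G_r$ and $\G_{s_0}$ are related by a diffeomorphism as in Lemma \ref{pot}(iii) with $a\le C(M^2\la)^{\alpha-1/4}$.

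The centred parts, multiplied by $1_{\{0\le s_0\le T_\eps\}}$, are summed by \eqref{mart}. The at most $M^6$ intervals with $s_0<0$ each contribute $\widetilde O(\la^{2+2\alpha})$. Altogether
\[
\mathcal E_{2\tau}\le\mathcal E_\tau+C\la^{-C\eta}M^{-1}+C\tau^{1/4}.
\]
In the stated range $\varrho\le C\la^{c_1/3}$, so $M^{-1}\le C\tau^{c_1c_2/9}$. The lemma follows for small $\eta$.
\end{proof}

\begin{theorem}\label{errors}
Under Assumption \ref{ass}, the following hold on $\Omega_N$ up to time $T_\eps$, for small $\eps$.
\begin{itemize}
\item[(i)] $\mathcal E_\tau\le\tau^{c_*}$ for all dyadic $\tau\in[\eps^3,\tau_0]$.
\item[(ii)] For some $\alpha'>\alpha$, $[n_t]_{\alpha'}\le C$ and $\|d_I\|_\infty\le C(|I|+\eps^3)^{(1+\alpha')/3}$.
\item[(iii)] Let $\tau=\la^3\in[\eps^{3/2},\tau_0]$ be dyadic. In discs of radius $\la/2$, $\G_t$ lies within $C\la^{3/2}|\log\la|$ of a line. Moreover $\|d_I\|_\infty\le C\tau^{1/2}|\log\tau|^2$ for $I\in\mathcal P_\tau$, and $\|\Theta_I\|_\infty\le C\tau^{1/3}$ for $|I|\le\tau$.
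\end{itemize}
\end{theorem}
\begin{proof}
Lemmas \ref{base} and \ref{step} give $\mathcal E_\tau\le C\tau^{2c_*}$ inductively, with $C$ independent of the number of steps. This is at most $\tau^{c_*}$ if $\tau_0$ is small. So (i) holds, and Assumption \ref{ind} is satisfied on all scales.

Up to $O(M^{-\infty})$, the field $\mathfrak H_t$ is stationary in $x$. For $s_0\ge0$ and $t\ge M^6$ its spectral density is
\begin{equation}\label{spec}
(4\sigma)^{-1}\la^{2\eta}\big(\widehat\varphi(k/M)-\widehat\varphi(Mk)\big)^2|k|^{-4},
\end{equation}
and for $s_0<0$ the density is smaller. So its deviation from a chord on $|x|\le1$ has variance $O(\la^{2\eta})$. A unit time increment has density bounded by \eqref{spec} times $C\min(1,|k|^3)$, hence variance $O(\la^{2\eta}\log M)$. Further, $|(\varphi_M*(\zeta H_t))''|\le CM^{\alpha-1}$ on $|x|\le1$, and $\|\psi^x\|_2+\|(1+|z|)\Delta\psi^x\|_1\le C$ there. Lemma \ref{approx}, \eqref{gauss} and \eqref{TG} now give, on $|x|\le\la$,
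\[
\inf_{l\text{ affine}}\|h_t-l\|_\infty\le C\la^{3/2}|\log\la|+C\la^{1+\alpha}M^{-1/2},\qquad\|h_I\|_\infty\le C\la^{3/2}|\log\la|^2+C\la^{1+\alpha}M^{-1/2},
\]
for $I\in\mathcal P_\tau$. Here $M$ exceeds a fixed negative power of $\la$. The scales $\tau\le\eps^{3-\eta_1/50}$ are covered by Lemma \ref{Rbound}. Campanato's criterion and dyadic chaining give (ii).

For $\la\ge\eps^{1/2}$ we have $M^{-1/2}\le\la^{2\eta}$, which gives the first two bounds in (iii). The last one follows from Lemmas \ref{resc} and \ref{lip}.
\end{proof}

\section{Uniqueness for the limit problem}\label{uniq}
In this section there is no $\eps$. We consider two solutions of \eqref{MS}, the second marked by a bar. They have the same deterministic initial curve, not necessarily smooth, and satisfy $\|\G\|_{T_*},\|\bar\G\|_{\bar T_*}\le K$. We may assume that they have the same exponent $c$ in (S3).

\subsection{Coordinates}
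Let $\Sigma$ be a smoothing of the initial curve. Use tubular coordinates $(x,y)$ around $\Sigma$, with $x$ the arclength and $y$ normalized so that the area element is $dx\,dy$. Up to a dyadic time $t_0$, the curves are graphs of functions $h_t$ and $\bar h_t$ that are small in $C^1$. Write the length of a graph as $\int\mathsf L(x,h,h_x)dx$. Given a small $\varsigma>0$, we choose $\Sigma$ and $t_0=t_0(K,\varsigma)$ so that $|\mathsf L_{pp}-1|\le\varsigma$ on the relevant range, where $p$ denotes the last argument.

Let $\Delta_j$ be the Littlewood-Paley projections in $x$. Taking $X=\psi(x)\partial_y$ near the curves in (S3) gives
\begin{equation}\label{S3g}
\Big\|\Delta_j\Big(\sum_{I=[s,s+\tau]\subset[0,t]}\big(\Theta_I(\cdot,h_s)+\Theta_I(\cdot,h_{s+\tau})\big)-\int_0^t\mathcal Q(h_r)dr\Big)\Big\|_\infty\le CN\tau^c2^{3j},
\end{equation}
where $\mathcal Q(h)=\sigma(\partial_x\mathsf L_p-\mathsf L_h)+\frac\varkappa2\pp$.

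Let $G$ be the mean-free Neumann Green function of $\D$. Put $B_t=GW^\circ_t$ and
\[
\mathcal S_tq(x)=\int G(x,h_t(x);x',h_t(x'))\,q(x')\,dx' .
\]
Up to a smooth function, this kernel is $-\frac1{2\pi}\log|x-x'|$ plus the logarithmic term of a difference quotient of a $C^{1,\alpha}$ map. Hence, with $m(q)$ the mean of $q$,
\[
2|\partial_x|\mathcal S_tq+m(q)=(1+\mathcal K_t)q,\qquad\|\mathcal K_t\|_{L^\infty\to C^{1/3}}\le C .
\]
If $(1+\mathcal K_t)q=0$, then $m(q)=0$ and $(\mathcal S_tq,q)=0$, so $q=0$. By the Fredholm alternative and compactness of the set of curves, $(1+\mathcal K_t)^{-1}$ is bounded on $L^\infty$, uniformly.

\subsection{The coupling}
For a small dyadic $\ell$ and $n_0=\lceil24/c\rceil$ we now put
\[
\delta=\ell^{10},\qquad\tau_2=\delta^{n_0},\qquad\tau_1=\tau_2^{n_0},\qquad\mathfrak m(r)=r^{1/4}(r+\tau_2)^{1/4}.
\]
Let $[\cdot]_{\mathfrak m}$ be the seminorm with modulus of continuity $\mathfrak m$, and let $\underline r$ be the last point of $\tau_1\mathbb Z$ not exceeding $r$. With $g=\bar h-h$, set
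\[
\mathcal N_t=\sup_{s\le t}[\partial_xg_s]_{\mathfrak m}+\sup_{I\subset[0,t]}\frac{\|g_I\|_\infty}{(|I|+\tau_2)^{1/2}}+\ell^{-3/2}\sup_{s\le t}\|g_s\|_\infty,
\]
and $t_*=t_0\wedge T_*\wedge\bar T_*\wedge\inf\{t:\mathcal N_t\ge\delta\}$. The function $\mathcal N$ is continuous and starts at $0$. Up to $t_*$, interpolation gives $\|g\|_{C^1}\le C\delta\ell^{1/2}$.

Let $\Psi_t(x,y)=(x,y+\zeta(y)g_t(x))$, where the cutoff $\zeta$ equals one near the curves. Then $\Psi_t$ maps $\G_t$ to $\bar\G_t$, and $\mathcal U_t\phi=(\phi\circ\Psi_t)\sqrt{\det\nabla\Psi_t}$ is unitary on $L^2(\D)$. We couple the noises by
\begin{equation}\label{couple}
(d\bar W_r^\circ,\phi)=(dW^\circ_r,\mathcal U_{\underline r}\phi)+\ell^{-3}(\chi_{\underline r}-\bar\chi_{\underline r},\phi)\,dr
\end{equation}
as long as $\underline r<t_*$, and by $d\bar W^\circ=dW^\circ$ afterwards.

The coupling is built successively on the intervals of $\mathcal P_{\tau_1}$. On each of them, sample the increments of $W^\circ$ and define those of $\bar W^\circ$ by \eqref{couple}. Then continue each solution according to its regular conditional law, given its own past and its own noise on the interval. The first solution has its original law. By Girsanov's theorem, the second has its original law under an equivalent measure. The squared $L^2(dt\,dz)$ norm of the drift is at most $C\ell^{-6}\delta$, so the two measures are at total variation distance $O(\ell^2)$.

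We write $A\preceq B$ if, for every $\kappa>0$, $|A|\le\ell^{-\kappa}B$ holds for all admissible parameters and all times up to $t_*$, with probability tending to one as $\ell\to0$. By (S1), for both solutions, $[h_x]_{\mathfrak m}\preceq1$, and $\|h_I\|_\infty\preceq|I|^{1/2}$ if $|I|\ge\tau_1$. By Lemma \ref{pot}(iii),
\begin{equation}\label{Qdiff}
\mathcal Q(\bar h)-\mathcal Q(h)=\sigma g_{xx}+\partial_xq_1+q_0,\qquad\|q_0\|_\infty\le C\delta,\qquad\big([q_1]_{\mathfrak m}-\sigma\varsigma[g_x]_{\mathfrak m}\big)_+\preceq\delta\ell^{1/2}.
\end{equation}

\begin{lemma}\label{diffeq}
For $I=[s,t]$ let $P_I=g_I+\ell^{-3}\int_Ig_r\,dr$. Then
\begin{equation}\label{geq}
(1+\mathcal K_s)P_I=\tfrac12\int_I\big(-\sigma|\partial_x|^3g+|\partial_x|\partial_xq_1\big)dr+F_I,
\end{equation}
where $\|\Delta_jF_I\|_\infty\preceq\delta\ell^{1/4}|I|^{1/2}+\tau_2^8$ whenever $2^j\le\tau_2^{-2}$ and $|I|\le\min(\ell^3,2^{-3j})$.
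\end{lemma}
\begin{proof}
We work modulo functions that are constant in $x$. By (S2), $\Theta_I=B_I+V_I$ with $V_I(z)=2\int\int_{h_s(x')}^{h_t(x')}G(z;x',y')\,dy'dx'$.

\textbf{1.} Let $I$, $r$ and $r'$ lie in an interval of length $\tau\ge\tau_1$. Then $V_I(x,h_r(x))-2\mathcal S_{r'}h_I(x)$ equals
\begin{equation}\label{Vrem}
2\int h_I(x')\int_0^1\big[G(x,h_r(x);x',h_s(x')+ah_I(x'))-G(x,h_{r'}(x);x',h_{r'}(x'))\big]da\,dx'.
\end{equation}
The region $|x-x'|\le\tau_1$ contributes $O(\tau_1|\log\tau_1|)$. Elsewhere $|\nabla G|\le C/|x-x'|$. So \eqref{Vrem} is $\preceq\tau$.

For $\tau\ge\tau_2$, \eqref{Vrem} changes by $\preceq\delta\tau$ when $h$ is replaced by $\bar h$. To see this, differentiate along the segment from $h$ to $\bar h$. The factor $h_I$ gives $g_I=O(\delta\tau^{1/2})$. In the bracket, replacing $g$ at all times by $g_{r'}$ costs $C\delta\tau^{1/2}/|x-x'|$. What remains is a difference of two values of $(g_{r'}(x)\partial_y+g_{r'}(x')\partial_{y'})G$. The gradient of this function in $(y,y')$ is $O(\|g\|_{C^1}/|x-x'|)$, since $|\nabla(\partial_y+\partial_{y'})G|\le C/|x-x'|$.

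Comparing two values of $r'$ gives the same two bounds for $(\mathcal S_r-\mathcal S_{r'})h_I$.

\textbf{2.} Put $\mathsf N_I=\int_IdB_r(\cdot,h_{\underline r})$ and $\mathsf C_I=B_I(\cdot,h_s)+B_I(\cdot,h_t)-2\mathsf N_I$. By \eqref{gauss},
\begin{equation}\label{Bmod}
|B_I(z)-B_I(z')|\preceq(|I|+\tau_1)^{1/2}(|z-z'|+\tau_1).
\end{equation}
So $\mathsf C_I\preceq\tau_1$ for $I\in\mathcal P_{\tau_1}$. Both bounds also hold with bars. We claim that
\begin{equation}\label{Cdiff}
\bar{\mathsf C}_I-\mathsf C_I\preceq\delta\tau_2\qquad\text{for }I\in\mathcal P_{\tau_2}.
\end{equation}
Write $\bar B=\bar B^0+\bar B^1$ according to the two terms in \eqref{couple}. Since $\nabla\bar B_I^1\preceq\ell^{-3}\delta|I|$, the part $\bar B^1$ satisfies \eqref{Cdiff}. The martingale $E_t=\int_0^td\bar B^0_r\circ\Psi_{\underline r}-B_t$ has kernel
\[
G(\Psi z,\Psi z')\sqrt{\det\nabla\Psi(z')}-G(z,z'),
\]
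whose $z$-gradient is $O(\|g\|_{C^1}/|z-z'|)$. Hence $E$ satisfies \eqref{Bmod} with the additional factor $\delta\ell^{1/2}$, and by \eqref{gauss} the expression $\mathsf C_I$ formed with $E$ in place of $B$ is $\preceq\delta\tau_2$.

On $I$ we have $|\Psi_r-\Psi_s|\le C\delta\tau_2^{1/2}$. So \eqref{gauss} gives $\bar B_I^0\circ\Psi_s-(B+E)_I\preceq\delta\tau_2$, and \eqref{Bmod} gives $\bar B_I^0\circ\Psi_t-\bar B_I^0\circ\Psi_s\preceq\delta\tau_2$. Since $\Psi_r(x,h_r)=(x,\bar h_r)$, this proves \eqref{Cdiff}.

The same kernel bound, together with the estimate of Step 1 for $\bar B^1$, gives for $|I|\le\ell^3$
\begin{equation}\label{Ndiff}
\Big\|\Delta_j\Big(\bar{\mathsf N}_I-\mathsf N_I-2\ell^{-3}\mathcal S_s\int_Ig_r\,dr\Big)\Big\|_\infty\preceq2^{-j}\delta\ell^{1/2}|I|^{1/2}+\delta|I|+\tau_2^{10}.
\end{equation}
Here we used $\ell^{-3}\|g\|_\infty(\|g\|_\infty+|I|^{1/2})\le2\delta$.

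\textbf{3.} Let $\mathcal R_I=4\mathcal S_sh_I+2\mathsf N_I-\int_I\mathcal Q(h_r)dr$. Only the first term is not additive in $I$. By Step 1, bisecting $I$ changes it by $\preceq|I|$, and there are $O(|\log\ell|)$ levels of bisection. We round $I$ to the grid $\tau_1\mathbb Z$, bisect down to length $\tau_1$, and use Steps 1 and 2 and \eqref{S3g}. This gives
\[
\|\Delta_j\mathcal R_I\|_\infty+\|\Delta_j\bar{\mathcal R}_I\|_\infty\preceq|I|+\tau_2^{10}\qquad(2^j\le\tau_2^{-2}).
\]
The same argument for differences, on the grid $\tau_2\mathbb Z$, gives
\[
\|\Delta_j(\bar{\mathcal R}_I-\mathcal R_I)\|_\infty\preceq\delta|I|+\delta^{12}\qquad(2^j\le\delta^{-4}).
\]
Taking the better of the two bounds, for all $2^j\le\tau_2^{-2}$ we obtain
\[
\|\Delta_j(\bar{\mathcal R}_I-\mathcal R_I)\|_\infty\preceq\delta2^{j/4}|I|+\delta^22^{-j}|I|^{1/2}+\tau_2^{10}.
\]

\textbf{4.} The kernel of $\bar{\mathcal S}_s-\mathcal S_s$ is $O(\|g\|_{C^1})$, and its $x$-derivative is $O(\|g\|_{C^1}/|x-x'|)$. Hence $\Delta_j(\bar{\mathcal S}_s-\mathcal S_s)\bar h_I\preceq2^{-j}\delta\ell^{1/2}|I|^{1/2}+\tau_2^{10}$. Testing (S2) and \eqref{couple} with $1$ gives $m(P_I)\preceq\delta\ell^{1/2}|I|^{1/2}+\tau_2^{10}$; for $\varkappa=1$ this mean is zero.

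Now apply $\frac12|\partial_x|$ to $\bar{\mathcal R}_I-\mathcal R_I$, and insert \eqref{Qdiff} and \eqref{Ndiff}. We obtain \eqref{geq} with
\[
\|\Delta_jF_I\|_\infty\preceq\delta\ell^{1/2}|I|^{1/2}+\delta2^{5j/4}|I|+\tau_2^8 .
\]
In the stated range $2^{5j/4}|I|^{1/2}\le|I|^{1/12}\le\ell^{1/4}$.
\end{proof}

\begin{lemma}\label{close}
If $\varsigma$ is small, then $\mathcal N_{t_*}\preceq\delta\ell^{1/6}$.
\end{lemma}
\begin{proof}
Let $A=\sup_{t\le t_*}[\partial_xg_t]_{\mathfrak m}\le\delta$. Uniformly in $\ell$, the seminorm $[g_x]_{\mathfrak m}$ is equivalent to $\sup_j\|\Delta_jg_x\|_\infty/\mathfrak m(2^{-j})$.

\textbf{1.} Let $|I|\le\ell^3$ and $r=(|I|+\tau_2)^{1/3}$. For $2^{-j}\ge r$, estimate $\Delta_j(1+\mathcal K_s)P_I$ by \eqref{geq}. The remaining blocks have total norm at most $CAr^{3/2}+Cr^{1/3}\|P_I\|_\infty$. Inverting $1+\mathcal K_s$ gives $\|P_I\|_\infty\preceq(A+\delta\ell^{1/4})r^{3/2}$. Since $g_t=\int_0^te^{-(t-s)/\ell^3}dP_s$, it follows that
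\begin{equation}\label{NA}
\mathcal N_{t_*}\preceq A+\delta\ell^{1/4}.
\end{equation}

\textbf{2.} We estimate $a_j=2^j\sup_t\|\Delta_jg_t\|_\infty/\mathfrak m(2^{-j})$. For $2^{-j}\ge\ell^{1/2}$, the bound $\|g\|_\infty\le\delta\ell^{3/2}$ gives $a_j\le C\delta\ell^{3/4}$. For $2^{-j}<\tau_2^2$, (S1) gives $a_j\preceq\tau_2^{1/4}\le\delta^2$.

In the range between, let $t_j=\min(\ell^3,2^{-3j})$ and $|I|\le t_j$. Then
\[
\|\Delta_j\mathcal K_sP_I\|_\infty\le C2^{-j/3}\|P_I\|_\infty\preceq\delta\ell^{1/6}t_j^{1/2}.
\]
Indeed, if $t_j\ge\tau_2$ then $\|P_I\|_\infty\le C\delta t_j^{1/2}$. Otherwise $2^{-j/3}\le\delta^2$, and $\|P_I\|_\infty\preceq t_j^{1/2}$ by (S1). So \eqref{geq} reads
\[
\big(\partial_t+\tfrac\sigma2|\partial_x|^3+\ell^{-3}\big)\Delta_jg=\tfrac12|\partial_x|\partial_x\Delta_jq_1+\partial_tF^j,
\]
where the increments of $F^j$ over times up to $t_j$ are $\preceq\delta\ell^{1/6}t_j^{1/2}$. On this frequency block the semigroup decays like $e^{-t/(Ct_j)}$. Duhamel's formula and \eqref{Qdiff} give $(a_j-C\varsigma A)_+\preceq\delta\ell^{1/6}$, with $C$ independent of $\varsigma$. Hence $A\preceq\delta\ell^{1/6}$ for small $\varsigma$, and \eqref{NA} concludes the proof.
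\end{proof}

\begin{theorem}\label{unique}
For any two $K$-solutions of \eqref{MS} with the same initial curve, the laws of $(S_K,\G_{\cdot\wedge S_K})$ coincide.
\end{theorem}
\begin{proof}
By Lemma \ref{close}, with probability tending to one, $\mathcal N$ stays below $\delta$ up to $t_0\wedge T_*\wedge\bar T_*$. The marginals of the couplings converge in total variation. So the couplings are tight, and a limit point is a coupling of the two original laws under which $\G=\bar\G$ up to $t_0\wedge T_*\wedge\bar T_*$. Both lifetimes are given by the same stopping rule applied to the curve. The laws therefore agree on $[0,t_0]$.

Conditioned on its past up to $t_0$, a solution that is still alive is again a solution, started from $\G_{t_0}$. Its stopping rule is determined by the past of the curve. The argument above shows that the conditional laws of the curves on $[t_0,2t_0]$ agree whenever these pasts agree. Since $t_0$ depends only on $K$, finitely many steps reach $T$.
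\end{proof}

\section{Sharp-interface limit}\label{limit}
We restore the superscript $\eps$ and state the main result.

\begin{theorem}\label{main}
Let $\eta>0$ be smaller than an absolute constant, let $\varkappa\in\{0,1\}$, and let Assumption \ref{ass} hold. Let $u^\eps$ solve \eqref{model} with $\gamma=0$.
\begin{itemize}
\item[(i)] With probability tending to one as $\eps\to0$,
\[
\sup_{t\le T_\eps}\|u^\eps_t-\theta(d_t^\eps/\eps)\|_\infty\le\tfrac12\eps^{1/2-\eta},
\]
and hence $T_\eps=T\wedge\inf\{t:\|\G^\eps\|_{t,\eps}\ge K\}$.
\item[(ii)] Problem \eqref{MS} has a $K$-solution starting from $\G_{00}$. Its lifetime $S_K$ is almost surely positive, and the law of $(S_K,\G_{\cdot\wedge S_K})$ is unique.
\item[(iii)] For all $K$ outside a countable set, $(T_\eps,d^\eps_{\cdot\wedge T_\eps})$ converges in law to $(S_K,d_{\cdot\wedge S_K})$ in $[0,T]\times C([0,T]\times\overline\D)$.
\item[(iv)] For each $t>0$, almost surely on $\{t<S_K\}$, the curve $\G_t$ is of class $C^{1,a}$ for every $a<1/2$ and for no $a>1/2$.
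\end{itemize}
\end{theorem}
\begin{proof}
Part (i) follows from Lemma \ref{Rbound} on letting $N\to\infty$.

\textbf{1.} By Theorem \ref{errors} and Lemma \ref{lip}, the stopped processes $d^\eps$ and $\Theta^\eps$ are bounded and asymptotically equicontinuous on $\Omega_N$. So $(T_\eps,d^\eps,\Theta^\eps,W^\circ)$ is tight along any sequence $\eps\to0$, jointly with the constants in Theorem \ref{errors}. By Skorokhod's theorem we may assume that a subsequence converges almost surely to some $(T_*,d,\Theta,W^\circ)$. Independence of the noise increments from the past is preserved in the limit. Hence $W^\circ$ is a Wiener process for the filtration generated by the limit.

By Theorem \ref{errors}(ii), the curves converge in $C^{1,\alpha}$ and the norms $\|\G^\eps\|_{t,\eps}$ converge to $\|\G\|_t$, uniformly in time. By (i), either $T_*=T$ or $\|\G\|_{T_*}=K$. The function $t\mapsto\|\G\|_t$ is continuous and starts below $K$, so $0<S_K\le T_*$.

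Theorem \ref{errors}(iii) gives (S1). Since $u^\eps\to\chi$ in $L^1$, (S2) holds. For fixed $\tau$ we have $\nabla U^\eps_s\to2n\,ds|_{\G_s}$ as measures, $\mathcal V_r[X]\to\sigma\int_{\G_r}\dv_\G X$, and $\pp^\tau\to\pp$ by Lemma \ref{pot}. So Theorem \ref{errors}(i) gives (S3) with $c=c_*$. Stopping at $S_K$ yields a $K$-solution, and Theorem \ref{unique} completes (ii).

\textbf{2.} By uniqueness, the laws for different $K$ are consistent. The map $K\mapsto S_K$ is nondecreasing, so it is almost surely continuous at each $K$ outside a countable set. Fix such a $K$ and apply Step 1 with the level $K+1$. The uniform convergence of the norms shows that the stopping times $T_\eps$ of level $K$ converge to $S_K$. The limit law does not depend on the subsequence, which proves (iii).

\textbf{3.} For (iv), fix $t>0$, $a>1/2$ and a small dyadic $\tau=\la^3$, and let $\eps\le\la^2$. Choose $s_0\in\tau\mathbb N$ so that $t$ corresponds to a time in $I'$, and choose an $\F_{s_0}$-measurable point $z_0\in\G^\eps_{s_0}$. By Lemma \ref{approx}(i) and \eqref{spec}, on $\Omega_N\cap\{t\le T_\eps\}$,
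\[
\la^{-3/2}\big(h_t(\la)-2h_t(0)+h_t(-\la)\big)=Y+O(\la^\eta),
\]
where $Y$ is conditionally Gaussian with variance bounded below. If $t<S_K$ and $[n_t]_a\le C_1$, then the left side is $O(C_1\la^{a-1/2})$ for small $\eps$. So this event has probability at most $\sup_\eps\mathbb P[\Omega_N^c]+C(\la^\eta+C_1\la^{a-1/2})$. Let $\la\to0$, and then $N,C_1\to\infty$.
\end{proof}

The theorem yields uniform convergence of the phases and of the zero level sets. This is the mode of convergence obtained in \cite{ABNP,BM} for large $\gamma$, now with a random limit.

\begin{corollary}
Let $K$ be as in Theorem \ref{main}(iii). For every sequence $\eps\to0$ there are copies of $u^\eps$ and $\G$ on one probability space such that, for every $r>0$,
\[
\sup_{t\le T_\eps\wedge S_K}\Big(\sup_{|d_t(z)|\ge r}|u^\eps_t(z)-\chi_t(z)|+\operatorname{dist}_H\big(\{u_t^\eps=0\},\G_t\big)\Big)\longrightarrow0\quad\text{in probability},
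\]
where $\operatorname{dist}_H$ is the Hausdorff distance.
\end{corollary}
\begin{proof}
Combine parts (i) and (iii) of Theorem \ref{main} with Skorokhod's theorem.
\end{proof}

\end{document}
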